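\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\Pbf}{\mathbf P}
\newcommand{\Ebf}{\mathbf E}
\newcommand{\one}{\mathbf 1}
\newcommand{\e}{\mathrm e}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\sV}{\mathsf V}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}

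\title{Local Limit Theorems on Higher-Rank Solvable Groups:\\
Random Slopes, Polytopes, and Boundary Corrections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let \(G=\Z^d\rtimes\Z^r\), where the action is faithful, diagonalizable over
\(\mathbb C\), and contains a hyperbolic matrix. Let \(\mu\) be any symmetric
probability measure whose finite support generates \(G\). We prove the local
limit theorem
\[
 \mu^{*n}(g)\sim C_\mu\,n^{(m-r)/6}\exp(-\kappa n^{1/3})
\]
along times of the appropriate parity. Here \(m\) is the number of rays
spanned by the weights of the action, so the polynomial exponent does not
depend on \(\mu\). The constant \(\kappa\) is the value of a Dirichlet
eigenvalue problem for polytopes with \(m\) facets. The theorem also holds
over products of local fields, and thus covers affine groups of
\(S\)-integers of every rank.

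We view the walk as an affine recursion with a critical random slope. The
slope determines \(\kappa\) and the power of \(n\). The additive term enters
only through a boundary correction on each facet, which is a series over the
time elapsed since contact with that facet.
\end{abstract}

\section{Introduction}\label{sec:intro}

Let \(x\mapsto A^x\) be a homomorphism from \(\Z^r\) to
\(\mathrm{GL}_d(\Z)\), and let \(G=\Z^d\rtimes\Z^r\), with product
\((b,x)(b',x')=(b+A^xb',x+x')\). Let \((B_n,Z_n)_{n\ge1}\) be independent
elements of \(G\) with a symmetric, finitely supported law \(\mu\). The
random walk \((Y_n,S_n)\), started at the identity, satisfies
\begin{equation}\label{eq:recursion}
 Y_{n+1}=Y_n+A^{S_n}B_{n+1},\qquad S_{n+1}=S_n+Z_{n+1}.
\end{equation}
After reversal of the increments, \(Y_n\) is the \(n\)th iterate of the
random affine maps \(y\mapsto A^{Z}y+B\). The slope is critical, because
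\(S\) is centered. We seek an asymptotic equivalent for the return
probability \(\mu^{*n}(\id)=\Pbf(Y_n=0,\,S_n=0)\).

Such an equivalent is known for every symmetric finitely supported walk on a
group of polynomial growth, by Alexopoulos \cite{Al02}, and on a hyperbolic
group, by Gou\"ezel \cite{Go}. For polycyclic groups of exponential growth,
Varopoulos \cite{Va} and Alexopoulos \cite{Al92} proved, respectively, the
upper and lower bounds in
\begin{equation}\label{eq:classical}
 \exp(-c_1n^{1/3})\le\mu^{*2n}(\id)\le\exp(-c_2n^{1/3}).
\end{equation}
Coulhon, Grigor'yan and Pittet \cite{CGP} and Pittet and Saloff-Coste
\cite{PS} extended these bounds to other solvable groups. Revelle \cite{Re}
found an equivalent of the form \(Cn^{1/6}\exp(-cn^{1/3})\) for one
generating set of the lamplighter group. Bartholdi and Woess \cite{BW}
treated simple random walk on Diestel--Leader graphs, and Bartholdi,
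Neuhauser and Woess \cite{BNW} studied the spectrum on horocyclic products of
several trees. Those computations depend on exact formulas for particular
measures. For polycyclic groups of exponential growth we know of no published
equivalent.

Theorem~\ref{thm:main} gives one for a class of such groups with arbitrary
rank \(r\), and for every symmetric finitely supported generating measure.
Our main concern is \(r\ge2\). There the walk \(S\) is confined to a polytope
of diameter of order \(L=n^{1/3}\), whose shape fluctuates and whose facets
are typically irrational. An equivalent requires the principal eigenvalue of
the confined walk, which is of order \(L^{-2}\), with an error \(o(L^{-3})\).
At that precision the eigenvalue depends on the arithmetic of \(A\) along
each facet. Modulo translations the polytope has \(m-r\) degrees of freedom,
and each contributes a factor \(n^{1/6}\). The resulting exponent is the same
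for all generating sets, which is not true of local limit exponents on
general groups \cite{Ca}.

Our boundary correction has a parallel in the treatment of critical random-slope recursions by
Gonz\'alez, Minuesa, del Puerto and Vidyashankar
\cite[Section~3.4 and Appendix~A]{GMPV}. For branching populations they split
a small-value functional into two factors. The scale depends only on the
logarithmic walk of the slopes. The constant is produced near the extremum of
that walk, and is a series indexed by the time elapsed after the extremum.
Each fixed term of the series converges. The tail is small because the
additive part of the recursion has many independent opportunities to act.

In the present problem there are \(m\) extrema, one for each facet.
Lemma~\ref{lem:fixed} proves convergence at a fixed time after contact with a
facet, with an average along the facet in place of their entrance law.
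Lemma~\ref{lem:tail} controls the tail: each return to the facet gives the
additive term a new opportunity to cause cancellation. The estimates of
\cite{GMPV} concern branching processes, and none is used here.

Other ingredients also have precedents. The passage from convolution
operators to random operators is standard for wreath products; see
\cite{GS,Ar}. The dominance of a single trap is the picture of Donsker and
Varadhan \cite{DV} and Sznitman \cite{Sz}. First-order boundary corrections
to eigenvalues occur in periodic homogenization \cite{MV}. Our variational
problem is a polytopal case of Jerison's Minkowski problem for the first
eigenvalue \cite{Je}. To show that its minimum is nondegenerate, we quantify
Colesanti's proof \cite{Co} of an inequality of Brascamp and Lieb \cite{BL}.

The hypotheses and results are in Section~\ref{sec:main}.
Section~\ref{sec:traps} reduces the return probability to the contribution of
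one trap. Section~\ref{sec:boundary} computes that contribution and proves
the theorem. Examples follow in Section~\ref{sec:examples}, and
Appendix~\ref{app:variational} supplies the facts about polytopes.

\section{Main results for random walks on solvable lattices}\label{sec:main}

Throughout, \(C\) and \(\gamma\) denote positive constants that may change
from line to line. For \(s\in\R^m\) we write \(\bar s:=s_1+\dots+s_m\), and
\(\one:=(1,\dots,1)\).

\subsection{Groups, weights, and polytopes}

Let \(\K_1,\dots,\K_d\) be local fields, among which \(\R\) and
\(\mathbb C\) are allowed. Let \(|a|_i\) be the factor by which
multiplication by \(a\) scales Haar measure on \(\K_i\). Given homomorphisms
\(\alpha_i:\Z^r\to\K_i^\times\), let \(\Z^r\) act on \(W:=\prod_i\K_i\) by
\(A^xw:=(\alpha_i(x)w_i)_i\). The \emph{weights} are the linear forms
\(\chi_i\) on \(\R^r\) that extend \(x\mapsto\log|\alpha_i(x)|_i\).

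\paragraph{Group hypothesis (G).}
The group \(G\) is a subgroup of \(W\rtimes\Z^r\) that projects onto
\(\Z^r\), and \(N:=G\cap W\) is discrete and cocompact in \(W\). The weights
are nonzero and span the dual of \(\R^r\).

\paragraph{Walk hypothesis (S).}
The probability measure \(\mu\) is symmetric, and its support is finite and
generates \(G\).

\medskip
Partition the indices into classes \(\mathcal C_1,\dots,\mathcal C_m\) of
positively proportional weights, and put
\[
 \ell_j:=\sum_{i\in\mathcal C_j}\chi_i,\qquad
 \ell:=(\ell_1,\dots,\ell_m):\R^r\to\R^m .
\]
Since \(A^xN=N\), the action preserves Haar measure, so \(\sum_j\ell_j=0\).
The map \(\ell\) is injective. Let \(\sV\) be the orthogonal complement of
its range; it has dimension \(m-r\ge1\).

Let \(p\) be the law of \(Z_1\). We give \(\R^r\) the Euclidean structure in
which \(p\) has identity covariance. Thus
\(\Delta=\sum_zp(z)\partial_z^2\) and \(|\ell_j|^2=\Ebf[\ell_j(Z_1)^2]\).
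Lebesgue measure is normalized so that \(\Z^r\) has covolume one. For
\(s\in\R^m\), consider the bounded polytope
\[
 P(s):=\{x\in\R^r:t_j(x)>0\text{ for all }j\},\qquad
 t_j(x):=s_j-\ell_j(x).
\]
Let \(\lambda(s)\) be the first Dirichlet eigenvalue of \(-\frac12\Delta\) on
\(P(s)\), with \(\lambda(s)=\infty\) if \(P(s)\) is empty. Define
\begin{equation}\label{eq:rate}
 I(s):=\bar s+\lambda(s),\qquad \kappa:=\inf_s I(s).
\end{equation}
Both terms of \(I\) are invariant under adding elements of \(\ell(\R^r)\),
and \(\lambda\) is homogeneous of degree \(-2\).

Let \(\Phi_s\) be the positive \(L^2\)-normalized eigenfunction, extended by
zero. On the open facet
\(\Gamma_j:=\{t_j=0,\ t_i>0\text{ for }i\ne j\}\), define \(g_j\ge0\) by
\(\nabla\Phi_s=-g_j\nabla\ell_j\). Let \(\omega_j\) be the measure on the
level hyperplanes of \(\ell_j\) determined by
\(\dd x=\dd\omega_j\dd\ell_j\).

\begin{proposition}[The optimal polytope]\label{prop:variational}
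The function \(I\) is convex and has a minimizer \(s^*\) with positive
coordinates, unique modulo \(\ell(\R^r)\). The limit
\[
 q(v):=\lim_{\tau\downarrow0}\tau^{-2}\{I(s^*+\tau v)-\kappa\}
\]
exists and is finite, locally uniformly in \(v\in\R^m\), and \(q(v)>0\) for
\(v\notin\ell(\R^r)\). At \(s=s^*\),
\begin{equation}\label{eq:balance}
 \tfrac12|\ell_j|^2\int_{\Gamma_j}g_j^2\dd\omega_j=1,\qquad 1\le j\le m.
\end{equation}
\end{proposition}

The proof is in Appendix~\ref{app:variational}. Note that
\(\lambda^*:=\lambda(s^*)\) and \(\overline{s^*}\) are positive and have sum
\(\kappa\).

\subsection{The local limit theorem}

\begin{theorem}[Local limit theorem in arbitrary rank]\label{thm:main}
Assume \textup{(G)} and \textup{(S)}. There is \(C_\mu\in(0,\infty)\) such
that, for every \(g\in G\),
\begin{equation}\label{eq:main}
 \mu^{*n}(g)\sim C_\mu\,n^{(m-r)/6}\exp(-\kappa n^{1/3})
\end{equation}
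as \(n\to\infty\) through the integers with \(\mu^{*n}(g)>0\).
\end{theorem}

The rate \(\kappa\) depends on \(\mu\) only through the covariance of
\(Z_1\). The translations \(B_n\) affect only \(C_\mu\), which is described
in \eqref{eq:constant}.

\section{Fourier decomposition and reduction to one trap}\label{sec:traps}

\subsection{The operators and common analytic tools}

Fix a nontrivial additive character \(\psi_i\) of each \(\K_i\), and put
\(\psi_\xi(w):=\prod_i\psi_i(\xi_iw_i)\). This identifies \(W\) with its
dual, and \(\psi_\xi(A^xw)=\psi_{A^x\xi}(w)\). The annihilator \(N^\perp\) is
an \(A\)-invariant lattice, and \(X:=W/N^\perp\) is the compact dual of
\(N\). We normalize Haar measure on \(W\) so that \(X\) has mass one.

Let \(\xi^j\) be the component of \(\xi\) in
\(W_j:=\prod_{i\in\mathcal C_j}\K_i\). For \(i\in\mathcal C_j\) write
\(\chi_i=c_i\ell_j\), so that \(c_i>0\) and
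\(\sum_{i\in\mathcal C_j}c_i=1\). For a constant \(\Theta\), put
\[
 h_j(\xi):=-\Theta-\max_{i\in\mathcal C_j}c_i^{-1}\log|\xi_i|_i,\qquad
 \cB(s):=\{\xi:h_j(\xi)>s_j\text{ for all }j\},\qquad U:=\cB(0).
\]
The function \(h_j\) depends only on \(\xi^j\). With
\(h=(h_1,\dots,h_m)\),
\begin{equation}\label{eq:boxes}
 h(A^x\xi)=h(\xi)-\ell(x),\qquad \vol\cB(s)\asymp\e^{-\bar s},\qquad
 \cB(s)\pm\cB(s)\subseteq\cB(s-C\one).
\end{equation}
Choose \(\Theta\) so large that \(U+U+U+U\) and the sets
\(U+A^{\mathbf e}U\), for signed coordinate vectors \(\mathbf e\), contain no
nonzero point of \(N^\perp\). By compactness of \(X\), there is a finite set
\(N_0\subset N\) such that
\begin{equation}\label{eq:detect}
 \sum_{b\in N_0}\{1-\operatorname{Re}\psi_\xi(b)\}\ge\gamma,
 \qquad \xi\notin U+N^\perp .
\end{equation}
These choices do not involve \(\mu\). We impose the next condition until the
last step of Section~\ref{subsec:proof}, where it is removed.

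\paragraph{Reduced hypothesis (R).}
The measure \(\mu\) is the convolution square of a symmetric probability
measure. Its support contains \(N_0\) and an element above each signed
coordinate vector.

\medskip
Distances in \(\Z^r\) are nearest-neighbor distances, and \(R\) denotes the
largest jump of \(S\). On \(\ell^2(\Z^r)\) define
\[
 (H_\xi f)(x):=\Ebf[\psi_\xi(A^xB_1)f(x+Z_1)],\qquad
 \cE_\xi(f):=\langle f,(1-H_\xi)f\rangle,
\]
where \(\langle f,g\rangle=\sum\overline fg\). Let \(H_{\xi,\Lambda}\) be the
compression of \(H_\xi\) to \(\ell^2(\Lambda)\).

The \emph{trap} of \(\xi\) is
\[
 \cT(\xi):=\{x\in\Z^r:A^x\xi\in U\}=\Z^r\cap P(h(\xi)),
\]
and its \emph{parameter} is \(h(\xi)\). The traps \emph{in the environment}
\(\xi\) are the nonempty sets \(\cT(\xi')\) with \(\xi'\in\xi+N^\perp\). We
ignore the null set on which some parameter is infinite. A site in no trap is
a \emph{wall site}. By the choice of \(\Theta\), distinct traps are disjoint
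and nonadjacent. Hence every site adjacent to a trap from outside is a wall
site.

\begin{lemma}[Fourier decomposition and domination]\label{lem:fourier}
We have \(0\le H_\xi\le1\), and
\begin{equation}\label{eq:fourier}
 \mu^{*n}(\id)=\int_XH_\xi^n(0,0)\dd\xi,\qquad
 H_{A^x\xi}^n(0,0)=H_\xi^n(x,x).
\end{equation}
There are \(\delta,\delta_1>0\), independent of \(\xi\), such that
\begin{align}
 |H_\xi(x,y)|&\le Q_\xi(x,y):=p(y-x)
   -\delta\one_{\{x=y\text{ is a wall site}\}},\label{eq:domination}\\
 \cE_\xi(f)&\ge\sum_{\xi'\in\xi+N^\perp}\cE^{h(\xi')}(|f|)
   +\delta_1\sum_{x\text{ wall}}|f(x)|^2.\label{eq:bracket}
\end{align}
Here, with \(\cT=\Z^r\cap P(s)\) and \(\partial\cT\) its inner boundary,
\[
 \cE^s(v):=\frac12\sum_{x,y\in\cT}p(y-x)\{v(x)-v(y)\}^2
   +\delta_1\sum_{x\in\partial\cT}v(x)^2 .
\]
\end{lemma}

\begin{proof}
The operators \(f\mapsto\psi_\xi(A^{\,\cdot}\,b)f(\cdot+z)\) form a unitary
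representation of \(G\), and \(H_\xi\) is the image of \(\mu\). By (R), it is
the square of a self-adjoint contraction. Moreover
\(H_\xi^n(x,x)=\sum_{b\in N}\mu^{*n}(b,0)\psi_{A^x\xi}(b)\), which gives
\eqref{eq:fourier}.

Off the diagonal, \eqref{eq:domination} is the triangle inequality. On the
diagonal it follows from \(H_\xi(x,x)\ge0\) and \eqref{eq:detect}. With
\(v=|f|\), we obtain
\begin{equation}\label{eq:diamagnetic}
 \cE_\xi(f)\ge\frac12\sum_{x,y}p(y-x)\{v(x)-v(y)\}^2
   +\delta\sum_{x\text{ wall}}v(x)^2 .
\end{equation}
Each inner boundary site \(x\) of a trap has a neighboring wall site \(y\),
and \(v(x)^2\le2\{v(x)-v(y)\}^2+2v(y)^2\). A given \(y\) is used at most
\(2r\) times. This proves \eqref{eq:bracket}.
\end{proof}

\subsection{Estimates on the exponential scale}

From now on \(L:=n^{1/3}\), so that \(\bar s+n\lambda(s)=LI(s/L)\).

\begin{lemma}[Compactness]\label{lem:compact}
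Suppose that \(L\to\infty\) and \(s/L\to s^\infty\). Let \(v\ge0\) be
supported in \(\Z^r\cap P(s)\), with \(\|v\|\to1\) and
\(\cE^s(v)=O(L^{-2})\). Then \(P(s^\infty)\ne\emptyset\). Along a
subsequence, \(L^{r/2}v(\lfloor L\,\cdot\rfloor)\) converges in \(L^2\) to
some \(v_\infty\in H_0^1(P(s^\infty))\), and
\[
 \liminf L^2\cE^s(v)\ge\frac12\int|\nabla v_\infty|^2\ge\lambda(s^\infty).
\]
\end{lemma}

\begin{proof}
Because of the boundary term in \(\cE^s\), the nearest-neighbor energy of
\(v\) on all of \(\Z^r\) is \(O(L^{-2})\). The rescaled supports are bounded.
The Kolmogorov--Riesz theorem gives an \(L^2\) limit
\(v_\infty\in H^1(\R^r)\) of norm one. It vanishes almost everywhere outside
the convex set \(P(s^\infty)\), so it belongs to \(H_0^1(P(s^\infty))\). On
each compact subset of \(P(s^\infty)\), the rescaled difference quotient in
direction \(z\) converges weakly to \(\partial_zv_\infty\). Lower
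semicontinuity and exhaustion complete the proof.
\end{proof}

Call a trap with parameter \(s\) \emph{huge} if \(\bar s>2\kappa L\), and
\emph{deep} if \(\lambda(s)\le2\kappa L^{-2}\). If a trap is not huge, a
lattice translation brings all its parameters into \((0,2\kappa L]\). In
particular it has diameter \(O(L)\). The function \(\lambda\) is continuous
where it is finite, so Lemma~\ref{lem:compact} and an argument by
contradiction give
\begin{equation}\label{eq:local-rough}
 \cE^s(v)\ge\bigl(\min\{\lambda(s),2\kappa L^{-2}\}-o(L^{-2})\bigr)
 \sum_{x\in P(s)}v(x)^2,
\end{equation}
uniformly over traps that are not huge.

A path of length \(n\) stays within distance \(Rn\) of its starting point.
Suppose that no huge trap comes within this distance of \(x\), and let
\(\lambda_x\) be the least \(\lambda(s)\) among the traps that do. By
\eqref{eq:bracket} and \eqref{eq:local-rough}, for every
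\(\Lambda\subseteq\Z^r\) containing \(x\),
\begin{equation}\label{eq:rough}
 0\le H_{\xi,\Lambda}^n(x,x)
 \le\exp\bigl(-\min\{n\lambda_x,2\kappa L\}+o(L)\bigr).
\end{equation}
Summing \eqref{eq:boxes} over integer parameters shows that
\(\vol\{\xi\in U:\overline{h(\xi)}>2\kappa L\}\le\e^{-2\kappa L+o(L)}\).
Therefore
\begin{equation}\label{eq:huge}
 \vol\{\xi\in X:\text{a huge trap comes within distance }2n^2\text{ of }0\}
 \le\e^{-2\kappa L+o(L)}.
\end{equation}

The next lemma shows that a second deep trap has an additional cost.

\begin{lemma}[Cost of a second trap]\label{lem:second}
For all \(s\in\R^m\) and \(a\ge0\),
\[
 \vol\Bigl(\cB(s)\cap\bigcup_{\nu\in N^\perp\setminus\{0\}}
   (\nu+\cB(a\one))\Bigr)\le C\e^{-a}\vol\cB(s).
\]
\end{lemma}

\begin{proof}
If \(s\ge0\), the set is empty. Suppose that some \(s_j<0\). For each \(\nu\)
with a nonempty intersection, choose a point \(\xi_\nu\) in it. That
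intersection lies in \(\xi_\nu+\cB((s\vee a\one)-C\one)\), so its volume is
at most \(C\e^{-a}\vol\cB(s\vee0)\). The sets \(\xi_\nu+\cB(s\vee0)\) lie in
\(\nu+U+U\), and hence are disjoint. They also lie in \(\cB(s-C\one)\).
Summing over \(\nu\) proves the claim.
\end{proof}

\subsection{The single-trap representation}

Let \(\cG_n(\eps)\) be the set of \(\xi\in W\) with the following two
properties:
\begin{enumerate}[label=\textup{(\roman*)}]
\item the component of \(h(\xi)/L-s^*\) in \(\sV\) has norm at most \(\eps\);
\item no other trap within distance \(n^2\) of \(\cT(\xi)\) is deep or huge.
\end{enumerate}
This set is \(A\)-invariant. Up to a null set, a fundamental domain for the
action on \(W\) is
\[
 \cD_n:=\{\xi:h(\xi)\in Ls^*+\ell([0,1)^r)+\sV\}.
\]
Let \(\Lambda(\xi)\) be the set of sites within distance \(2Rn\) of
\(\cT(\xi)\).

\begin{proposition}[Reduction to one trap]\label{prop:one-trap}
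There is a sequence \(\eps_n\to0\), with \(\eps_n\sqrt L\to\infty\), such
that \(\cG_n:=\cG_n(\eps_n)\) satisfies
\begin{align}
 \int_{U\setminus\cG_n}\e^{-n\lambda(h(\xi))}\dd\xi
   &=o(\e^{-\kappa L}),\label{eq:irregular}\\
 \mu^{*n}(\id)&=\int_{\cG_n\cap\cD_n}\Tr H_{\xi,\Lambda(\xi)}^n\dd\xi
   +o(\e^{-\kappa L}).\label{eq:one-trap}
\end{align}
\end{proposition}

\begin{proof}
We show that, for fixed small \(\eps\), both errors are at most
\(\e^{-(\kappa+\gamma_\eps)L}\) for large \(n\), with \(\gamma_\eps>0\). It
then suffices to let \(\eps\) decrease slowly with \(n\).

In \eqref{eq:irregular}, first discard the environments in \eqref{eq:huge}.
Divide the rest of \(U\) into the cells \(\{k<h\le k+\one\}\), where
\(k\in\Z_{\ge0}^m\) and \(\bar k\le2\kappa L\). There are polynomially many
cells. The integral over one of them is at most
\begin{equation}\label{eq:cell}
 \e^{-n\lambda(k+\one)}\vol\cB(k)\le C\exp\{-LI((k+\one)/L)\}.
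\end{equation}
If (i) fails somewhere in the cell, then
\(I((k+\one)/L)\ge\kappa+\gamma_\eps\) by
Proposition~\ref{prop:variational}.

If (ii) fails at \(\xi\), there is a second deep trap. By
\eqref{eq:inradius} below, it contains a site \(y\), within distance
\(2n^2\) of \(0\), at which all its functions \(t_j\) exceed \(\gamma L\).
Thus \(A^y\xi\in\nu+\cB(\gamma L\one)\) for some nonzero \(\nu\in N^\perp\).
Apply Lemma~\ref{lem:second} to \(A^y\cB(k)=\cB(k-\ell(y))\) and sum over
\(y\). The bound \eqref{eq:cell} gains a factor \(\e^{-\gamma L+o(L)}\) on
this part of the cell. This proves the first estimate.

Next let \(X_n\subseteq X\) consist of the classes having a lift in
\(\cG_n(\eps)\) whose trap is within distance \(Rn\) of \(0\). Such a trap is
deep, so the lift is unique. Outside \(X_n\), use \eqref{eq:huge} and
\eqref{eq:rough}, and translate the trap attaining \(\lambda_0\) so that it
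contains the origin. There are polynomially many translations, whence
\[
 \int_{X\setminus X_n}H_\xi^n(0,0)\dd\xi\le\e^{-2\kappa L+o(L)}
 +\e^{o(L)}\int_{U\setminus\cG_n(\eps)}\e^{-n\lambda(h(\xi))}\dd\xi .
\]
On \(X_n\), lift the integral to \(W\) and decompose \(W\) into the images of
\(\cD_n\). By \eqref{eq:fourier},
\[
 \int_{X_n}H_\xi^n(0,0)\dd\xi=\int_{\cG_n(\eps)\cap\cD_n}\
 \sum_{\operatorname{dist}(x,\cT(\xi))\le Rn}
 H_{\xi,\Lambda(\xi)}^n(x,x)\dd\xi .
\]
By (ii) and \eqref{eq:rough}, the remaining sites of \(\Lambda(\xi)\)
contribute at most \(\e^{-2\kappa L+o(L)}\) to the trace. The domain of
integration lies in \(U\), so \eqref{eq:one-trap} follows.
\end{proof}

\section{The boundary correction: proofs and transfer}\label{sec:boundary}

In this section \(\Gamma_j\) and \(g_j\) refer to \(P(s^*)\).

\subsection{Averages along a facet}

For each \(j\), fix a signed coordinate vector \(\mathbf e_j\) with
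\(\ell_j(\mathbf e_j)>0\). Let \(\pi_j\) be the projection along
\(\mathbf e_j\) onto the hyperplane \(\{\ell_j=s_j^*\}\).

\begin{lemma}[Facet averages]\label{lem:average}
Let \(f\) be continuous on \(W_j\setminus\{0\}\), with
\(|f|\le C\e^{-\gamma|h_j|}\). There is a bounded, continuous,
\(A\)-invariant function \(\cM_jf\) with the following property. For every
Riemann integrable function \(F\) of bounded support on
\(\{\ell_j=s_j^*\}\),
\[
 L^{1-r}\sum_{x\in\Z^r}f(A^x\zeta)F(\pi_j(x/L))
 \longrightarrow\cM_jf(\zeta)\int F\dd\omega_j,
\]
uniformly in \(\zeta\in W_j\setminus\{0\}\).
\end{lemma}

\begin{proof}
Write \(\Z^r=\Z\mathbf e_j\oplus\Z^{r-1}\), and put
\(\widetilde f(\zeta):=\ell_j(\mathbf e_j)\sum_{k\in\Z}
f(A^{k\mathbf e_j}\zeta)\). This is a continuous function on the compact
space \((W_j\setminus\{0\})/\langle A^{\mathbf e_j}\rangle\). The weights in
\(\mathcal C_j\) are proportional. Hence the image of \(\Z^{r-1}\) in
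\((\prod_{i\in\mathcal C_j}\K_i^\times)/\langle A^{\mathbf e_j}\rangle\) has
compact closure. Let \(\cM_jf\) be the average of \(\widetilde f\) over this
compact group. By Weyl's equidistribution theorem, the averages of
\(y\mapsto\widetilde f(A^y\zeta)\) over large cubes of \(\Z^{r-1}\) converge
to \(\cM_jf(\zeta)\), uniformly in \(\zeta\) and in the position of the cube.
Sum first along \(\mathbf e_j\), and then approximate \(F\) by step
functions.
\end{proof}

The effect of the recursion \eqref{eq:recursion} near facet \(j\) is recorded
by the functions
\[
 u_{j,k}(\zeta):=\Ebf\bigl[\psi_\zeta(Y_k)\,
   (h_j(\zeta)-\ell_j(S_k))^+\bigr],
 \qquad\zeta\in W_j\setminus\{0\},\quad k\ge0.
\]
The difference \(u_{j,1}-u_{j,0}\) vanishes for \(h_j<-C\). It is
\(O(\e^{-\gamma h_j})\) as \(h_j\to\infty\), because \(Z_1\) is centered and
\(\psi_\zeta(B_1)-1=O(\e^{-\gamma h_j(\zeta)})\). Also
\(|u_{j,k}|\le C_k(1+|h_j|)\). For \(T\ge1\) we may therefore define the
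bounded \(A\)-invariant functions
\begin{equation}\label{eq:a}
 a_{j,T}:=\frac2{|\ell_j|^2}\operatorname{Re}
 \cM_j\bigl(\overline{(u_{j,1}-u_{j,0})}\,u_{j,T}\bigr).
\end{equation}

\begin{proposition}[Contribution of one trap]\label{prop:trace}
There are numbers \(\eta_T\to0\) such that, for every \(T\),
\[
 \limsup_{n\to\infty}\sup_{\xi\in\cG_n\cap\cD_n}
 \Bigl|\log\Tr H_{\xi,\Lambda(\xi)}^n+n\lambda(h(\xi))
   -\sum_{j=1}^ma_{j,T}(\xi^j)\Bigr|\le\eta_T .
\]
\end{proposition}

It is enough to prove the bound along an arbitrary sequence
\(\xi=\xi_n\in\cG_n\cap\cD_n\), with \(\eta_T\) independent of the sequence.
Fix such a sequence, and write
\[
 s=h(\xi),\quad\lambda=\lambda(s),\quad\cT=\cT(\xi),\quad
 H=H_{\xi,\Lambda(\xi)},\quad\cL=1-H.
\]
Then \(s/L\to s^*\) and \(t_j(x)=h_j(A^x\xi)\). Let \(t(x)\) and \(\rho(x)\)
be the smallest and the second smallest of the numbers \(t_j(x)\).

\subsection{The innovation estimate}

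We compare the ground state of \(\cL\) with that of the polytope. Put
\[
 \phi(x):=L^{-r/2}\Phi_{s/L}(x/L),\qquad D:=(\cL-\lambda)\phi .
\]
By Lemma~\ref{lem:regularity}, \(\|\phi\|\to1\). The innovation \(D\) is
supported in the \(R\)-neighborhood \(\cT^+\) of \(\cT\), where \(t\ge-C\).

For a large constant \(K\), let \(\Gamma_j^K\) be the part of \(\Gamma_j\) on
which \(s_i^*-\ell_i\ge1/K\) for all \(i\ne j\). Set
\[
 \Omega_j:=\{x\in\Z^r:|t_j(x)|\le K,\ \pi_j(x/L)\in\Gamma_j^K\},\qquad
 \Omega:=\bigcup_j\Omega_j .
\]
For large \(n\), we have \(t_i\ge L/(2K)\) on \(\Omega_j\) for all
\(i\ne j\). Every site of \(\cT^+\setminus\Omega\) then satisfies \(t>K\) or
\(\rho\le2L/K\).

\begin{lemma}[Concentration of the innovation on the facets]\label{lem:innovation}
There is \(C\), independent of \(K\), such that for large \(n\)
\begin{equation}\label{eq:innovation}
 \sum_x\bigl\{(1+|t|)^2|D|^2+\phi|D|\bigr\}\le\frac C{L^3},\qquad
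 \sum_{x\notin\Omega}\bigl\{(1+|t|)^2|D|^2+\phi|D|\bigr\}\le\frac C{KL^3}.
\end{equation}
Moreover, every \(f\) supported in \(\cT^+\) satisfies
\begin{equation}\label{eq:hardy-dual}
 \langle f,\cL^{-1}f\rangle\le C\|(1+|t|)f\|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Lemma~\ref{lem:regularity} gives \(\phi\le CL^{-r/2-1}t^+\). We claim that on
\(\cT^+\),
\[
 |D|\le CL^{-r/2-1}\bigl\{\e^{-\gamma|t|}+(1+|\rho|)^{-3}\bigr\}.
\]
Where \(t\) is bounded, this follows from the bound on \(\phi\). Where \(t\)
is large, the phases in \(H\) are \(1+O(\e^{-\gamma t})\), and replacing them
by one costs the first term. Then expand \(\Ebf\phi(x+Z_1)\) to fourth order.
The odd terms vanish by symmetry, and the quadratic term is
\(-\lambda\phi(x)\). By Lemma~\ref{lem:regularity}, the remainder is
\(O(L^{-r/2-4}(\rho/L)^{-3})\). This proves the claim. The summand in
\eqref{eq:innovation} is thus at most
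\begin{equation}\label{eq:summand}
 CL^{-r-2}\bigl\{\e^{-\gamma|t|}+(1+|\rho|)^{-2}\bigr\}.
\end{equation}

For \(1\le k\le k'\),
\[
 \#\{x\in\cT^+:t(x)\le k,\ \rho(x)\le k'\}\le Ckk'L^{r-2}.
\]
If the two smallest \(t_j\) come from independent forms, this is a volume
bound. If they come from opposite forms, then \(k'\ge\gamma L\), and the
bound \(CkL^{r-1}\) suffices. It follows that the second term of
\eqref{eq:summand} has sum \(O(L^{-4}\log L)\). The first has sum
\(O(L^{-3})\). Its sum over the sites with \(t>K\) or \(\rho\le2L/K\) is at
most \(CK^{-1}L^{-3}\). This proves \eqref{eq:innovation}.

If \(x\in\cT\) and \(t(x)=t_j(x)\), the ray from \(x\) in direction
\(\mathbf e_j\) leaves \(\cT\), at a wall site, within \(C(1+t(x))\) steps.
Apply the discrete Hardy inequality
\[
 \sum_{k=0}^M\frac{v_k^2}{(1+k)^2}
 \le C\Bigl\{v_0^2+\sum_{k=1}^M(v_k-v_{k-1})^2\Bigr\}
\]
to the modulus of a function \(g\), along every maximal coordinate segment of
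\(\cT\), starting from the wall site at either end. The sites of
\(\cT^+\setminus\cT\) are within distance \(R\) of a wall site. By
\eqref{eq:diamagnetic}, we obtain
\(\sum_{\cT^+}|g|^2(1+|t|)^{-2}\le C\cE_\xi(g)\). The same inequality
\eqref{eq:diamagnetic} shows that \(\cL\) is positive definite. Now
\eqref{eq:hardy-dual} follows from
\(\langle f,\cL^{-1}f\rangle=\sup_g|\langle g,f\rangle|^2/\cE_\xi(g)\), where
\(g\) ranges over the nonzero elements of \(\ell^2(\Lambda(\xi))\).
\end{proof}

\subsection{Fixed horizons and tail localization}

The correction to \(\lambda\) will involve the series
\(\langle D,\cL^{-1}D\rangle=\sum_{k\ge0}\langle D,H^kD\rangle\). We treat its
first \(T\) terms and its tail separately.

\begin{lemma}[Convergence at a fixed horizon]\label{lem:fixed}
For every fixed \(T\),
\[
 L^3\Bigl\{\sum_{k<T}\langle D,H^kD\rangle-\langle D,\phi\rangle\Bigr\}
 =\sum_ja_{j,T}(\xi^j)+o(1).
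\]
\end{lemma}

\begin{proof}
The left side is real and equals \(L^3\sum_x\overline{D(x)}J(x)\), where
\[
 J:=\sum_{k<T}H^kD-\phi=-H^T\phi-\lambda\sum_{k<T}H^k\phi .
\]
By \eqref{eq:innovation} and \(\|H\|\le1\), restricting the sum to \(\Omega\)
changes the left side by at most \(CTK^{-1/2}\).

Let \(x\in\Omega_j\), and let \(y\) be at bounded distance from \(x\). The
last assertion of Lemma~\ref{lem:regularity} gives, uniformly,
\[
 L^{r/2+1}\phi(y)=g_j(\pi_j(x/L))\,t_j(y)^++o(1).
\]
The other \(t_i(y)\) are of order \(L\). Hence
\(\psi_\xi(A^yb)=\psi_{A^y\xi^j}(b)+o(1)\) for each possible value \(b\) of
\(B_1\). For \(k\le T\), it follows that
\[
 L^{r/2+1}H^k\phi(x)=g_j(\pi_j(x/L))\,u_{j,k}(A^x\xi^j)+o(1).
\]
Since \(\lambda\to0\),
\[
 L^{r+2}\,\overline{D(x)}J(x)=g_j(\pi_j(x/L))^2
 \bigl(\overline{(u_{j,1}-u_{j,0})}\,u_{j,T}\bigr)(A^x\xi^j)+o(1).
\]
There are \(O(L^{r-1})\) sites in \(\Omega_j\). In the sum of the main terms,
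dropping the restriction \(|t_j|\le K\) changes the result by at most
\(C_T\e^{-\gamma K}\). Apply Lemma~\ref{lem:average} with
\(F=g_j^2\one_{\Gamma_j^K}\), let \(K\to\infty\), and use
\eqref{eq:balance}.
\end{proof}

\begin{lemma}[Tail localization]\label{lem:tail}
There are \(\eta_T\to0\), independent of the sequence \((\xi_n)\), such that
\[
 \limsup_{n\to\infty}L^3\langle D,H^T\cL^{-1}D\rangle\le\eta_T .
\]
\end{lemma}

\begin{proof}
Put \(D_\Omega:=D\one_\Omega\). Since \(0\le H^T\cL^{-1}\le\cL^{-1}\),
Lemma~\ref{lem:innovation} gives
\[
 \langle D,H^T\cL^{-1}D\rangle
 \le2\langle D_\Omega,H^T\cL^{-1}D_\Omega\rangle+CK^{-1}L^{-3}.
\]
By \eqref{eq:domination} and the Schur test,
\begin{equation}\label{eq:schur}
 \langle D_\Omega,H^T\cL^{-1}D_\Omega\rangle
 \le CL^{-3}\max_{x\in\Omega}\sum_{k\ge T}\sum_{y\in\Omega}Q_\xi^k(x,y).
\end{equation}

The kernel \(Q_\xi\) describes the walk \(S\), killed with probability
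\(\delta/p(0)\) whenever it makes a zero step at a wall site. Let
\(\mathcal V\) be the set of sites within distance \(C_0K\) of a wall site,
where \(C_0\) is a large constant. From any site of \(\mathcal V\), the walk
is killed within \(C_0K+1\) steps with probability at least some
\(\gamma_K>0\). Thus, from any starting point, the expected number of visits
to \(\mathcal V\) before killing is at most a constant \(C_K\).

Let \(x\in\Omega_j\), and let \(y\) be within distance \(RT\) of \(x\), with
\(|\ell_j(y-x)|\le1\). For large \(n\), the line \(y+\Z\mathbf e_j\) crosses
the boundary of \(\cT\) within distance \(C_0K\) of \(y\). So
\(y\in\mathcal V\), and in particular \(\Omega\subseteq\mathcal V\). By
Markov's inequality, the probability of surviving \(T\) steps from \(x\) is
at most
\[
 \theta_K(T):=\max_j\inf_{M\ge1}\Bigl\{
 \Pbf\bigl(\#\{k\le T:|\ell_j(S_k)|\le1\}<M\bigr)+\frac{C_K}M\Bigr\}.
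\]
Each \(\ell_j(S)\) is a centered real random walk, hence recurrent. Therefore
\(\theta_K(T)\to0\) as \(T\to\infty\). By the Markov property at time \(T\),
the maximum in \eqref{eq:schur} is at most \(C_K\theta_K(T)\). Take
\(\eta_T:=C\inf_K\{K^{-1}+C_K\theta_K(T)\}\), with the infimum over large
\(K\).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:trace}]
Let \(E_1\le E_2\le\dots\le1\) be the eigenvalues of \(\cL\), with
orthonormal eigenvectors \(f_i\). By \eqref{eq:bracket} and
\eqref{eq:local-rough}, \(\liminf L^2E_1\ge\lambda^*\). The Rayleigh quotient
of \(\phi\) is \(\lambda+O(L^{-3})\) by \eqref{eq:innovation}. Hence
\(L^2E_1\to\lambda^*\).

We claim that
\begin{equation}\label{eq:gap}
 \liminf L^2E_2>\lambda^* .
\end{equation}
Suppose that unit vectors \(f\in\ell^2(\Lambda(\xi))\) satisfy
\(L^2\cE_\xi(f)\to\lambda^*\). No other trap meeting \(\Lambda(\xi)\) is deep
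or huge. By \eqref{eq:bracket} and \eqref{eq:local-rough}, the mass of \(f\)
outside \(\cT\) tends to zero. Lemma~\ref{lem:compact} and simplicity of
\(\lambda^*\) then show that the rescaled modulus \(|f|\) tends to
\(\Phi_{s^*}\) in \(L^2\). If \eqref{eq:gap} failed, this would apply along a
subsequence to \(f_1\), to \(f_2\), and to each
\((f_1+\mathrm i^kf_2)/\sqrt2\). The identity
\[
 4f_1\overline{f_2}=\sum_{k=0}^3\mathrm i^k|f_1+\mathrm i^kf_2|^2
\]
would give \(\sum|f_1f_2|\to0\), whereas
\(\sum|f_1||f_2|\to\int\Phi_{s^*}^2=1\). This proves \eqref{eq:gap}.

Write \(\phi=\sum_ib_if_i\), so that \(D=\sum_ib_i(E_i-\lambda)f_i\). Then
\begin{equation}\label{eq:identity}
 \langle D,\phi\rangle-\langle D,\cL^{-1}D\rangle
 =\sum_i|b_i|^2(E_i-\lambda)\frac\lambda{E_i}.
\end{equation}
For \(i\ge2\), \eqref{eq:gap} gives \(E_i-\lambda\ge\gamma E_i\). Using also
\(1\le(1-E_i)^T+TE_i\), we find
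\[
 \lambda|b_i|^2\le C\,\frac{|b_i|^2(E_i-\lambda)^2}{E_i}\,\frac\lambda{E_i}
 \le C\,\frac{|b_i|^2(E_i-\lambda)^2}{E_i}\bigl\{(1-E_i)^T+T\lambda\bigr\}.
\]
Consequently,
\[
 \lambda\sum_{i\ge2}|b_i|^2
 \le C\langle D,H^T\cL^{-1}D\rangle+CT\lambda\langle D,\cL^{-1}D\rangle .
\]
Lemma~\ref{lem:innovation} gives \(\langle D,\cL^{-1}D\rangle=O(L^{-3})\).
Since \(T\) is arbitrary, Lemma~\ref{lem:tail} shows that the left side is
\(o(L^{-3})\). Thus \(|b_1|\to1\), and the terms with \(i\ge2\) in
\eqref{eq:identity} have sum \(o(L^{-3})\). We conclude that
\[
 \lambda-E_1=\langle D,\cL^{-1}D\rangle-\langle D,\phi\rangle+o(L^{-3}).
\]
Insert \(\cL^{-1}=\sum_{k<T}H^k+H^T\cL^{-1}\). Since \(n=L^3\),
Lemmas~\ref{lem:fixed} and~\ref{lem:tail} give
\[
 \limsup_{n\to\infty}\Bigl|n(\lambda-E_1)-\sum_ja_{j,T}(\xi^j)\Bigr|
 \le\eta_T .
\]
Finally, \(|\Lambda(\xi)|\) is polynomial in \(n\). By \eqref{eq:gap} and
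\(nE_1^2\to0\), we have \(\Tr H^n\sim(1-E_1)^n\sim\e^{-nE_1}\).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{subsec:proof}

\begin{proof}
\emph{Step 1: integration over the trap.}
Assume (R), and fix \(T\). Write Haar measure on \(W\) as a product of Haar
measures on the \(W_j\). Let \(\varpi_j\) be the image under \(h_j\) of
\(\exp\{h_j(\zeta)+a_{j,T}(\zeta)\}\dd\zeta\). The map \(A^x\) multiplies
Haar measure on \(W_j\) by \(\e^{\ell_j(x)}\). Hence \(\varpi_j\) is a
nonzero Radon measure on \(\R\), invariant under \(\ell_j(\Z^r)\). Being
periodic, it has a mean density \(K_{j,T}\in(0,\infty)\). Put
\(\varpi:=\bigotimes_j\varpi_j\), and consider
\[
 \mathcal J_{n,T}:=\int_{\cG_n\cap\cD_n}
 \exp\Bigl\{-n\lambda(h(\xi))+\sum_ja_{j,T}(\xi^j)\Bigr\}\dd\xi .
\]
By \eqref{eq:irregular}, dropping condition (ii) from the definition of
\(\cG_n\) changes this by \(o(\e^{-\kappa L})\). What remains is the integral
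of \(\e^{-LI(s/L)}\) against \(\varpi\), over a fundamental domain for
\(\ell(\Z^r)\) and subject to (i). We average over \(M^r\) such domains,
where \(M=\lfloor\sqrt L\rfloor\):
\[
 \mathcal J_{n,T}=M^{-r}
 \int_{Ls^*+\ell([0,M)^r)+\{v\in\sV:|v|\le\eps_nL\}}
 \e^{-LI(s/L)}\varpi(\dd s)+o(\e^{-\kappa L}).
\]

Substitute \(s=Ls^*+\sqrt L\,v\). The image of \(L^{-m/2}\varpi\) converges
vaguely to \(\prod_jK_{j,T}\) times Lebesgue measure, and its mass on unit
cubes is uniformly bounded. By Proposition~\ref{prop:variational},
\(L\{I(s^*+v/\sqrt L)-\kappa\}\to q(v)\) locally uniformly. By convexity,
these functions are eventually at least \(\gamma|v|\) for \(v\in\sV\) with
\(|v|\ge1\). Therefore
\begin{equation}\label{eq:constant}
 \mathcal J_{n,T}\sim C_T\,L^{(m-r)/2}\e^{-\kappa L},\qquad
 C_T:=\prod_{j=1}^mK_{j,T}\int_{\ell([0,1)^r)+\sV}\e^{-q(v)}\dd v
 \in(0,\infty).
\end{equation}
By Propositions~\ref{prop:one-trap} and~\ref{prop:trace}, the lower and upper
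limits of \(L^{-(m-r)/2}\e^{\kappa L}\mu^{*n}(\id)\) lie in
\([\e^{-\eta_T}C_T,\e^{\eta_T}C_T]\). They are thus positive and finite, and
their ratio is at most \(\e^{2\eta_T}\) for every \(T\). This proves
\eqref{eq:main} for \(g=\id\) under (R), with \(C_\mu=\lim_TC_T\).

\medskip
\noindent\emph{Step 2: removal of \textup{(R)}.}
Let \(G_0\) be the subgroup generated by the support of \(\mu^{*2}\). It has
index at most two. After identifying its projection with \(\Z^r\), we see
that it satisfies (G) with the same weights. The supports of \(\mu^{*2k}\)
increase to \(G_0\), so \(\mu^{*2k}\) satisfies (R) on \(G_0\) for large
\(k\). Passing to this measure multiplies \(\lambda\) by \(2k\), and hence
\(\kappa\) by \((2k)^{1/3}\). Step~1 therefore gives \eqref{eq:main} at
\(g=\id\) along multiples of \(2k\). The sequence \(\mu^{*2n}(\id)\) is
nonincreasing, and consecutive values of the right side of \eqref{eq:main}
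have ratio tending to one. So the result holds along all even times.

\medskip
\noindent\emph{Step 3: other endpoints.}
We use the ratio limit argument associated with Avez \cite{Av}. Put
\[
 d_n(g):=\mu^{*2n}(\id)-\mu^{*2n}(g)
 =\tfrac12\|\delta_g*\mu^{*n}-\mu^{*n}\|_2^2 .
\]
Then \(\sqrt{d_n}\) is subadditive on \(G\), and
\[
 \sum_g\mu^{*2}(g)d_n(g)=\mu^{*2n}(\id)-\mu^{*(2n+2)}(\id)
 =o(\mu^{*2n}(\id)).
\]
Hence \(\mu^{*2n}(g)\sim\mu^{*2n}(\id)\) for every \(g\in G_0\). If \(g\) can
be reached at an odd time, use
\(\mu^{*(2n+1)}(g)=\sum_{g'}\mu(g')\mu^{*2n}(g'^{-1}g)\), in which each
\(g'^{-1}g\) belongs to \(G_0\).
\end{proof}

\section{Examples and discussion}\label{sec:examples}

\paragraph{Polycyclic groups.}
Let \(A:\Z^r\to\mathrm{GL}_d(\Z)\) be injective and diagonalizable over
\(\mathbb C\), and suppose that some \(A^x\) has no eigenvalue of modulus
one. Then \(\R^d\) splits into invariant real and complex lines, and no
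weight vanishes. If the weights had a nontrivial common kernel, infinitely
many of the integer matrices \(A^x\) would lie in a bounded set, contrary to
injectivity. Thus \(\Z^d\rtimes\Z^r\) satisfies (G).

\paragraph{Affine groups of \(S\)-integers.}
Let \(\mathcal O_S\) be the ring of \(S\)-integers of a global field, where
\(S\) is finite, contains the archimedean places, and has at least two
elements. Let \(\mathcal U\) be a torsion-free subgroup of finite index in
\(\mathcal O_S^\times\). By the unit theorem,
\(\mathcal O_S\rtimes\mathcal U\) satisfies (G) with \(m=|S|=r+1\). Each
\(P(s)\) is then a simplex, and \(\lambda(s)=\lambda_1/\bar s^{\,2}\) for a
constant \(\lambda_1\). Hence
\[
 \mu^{*n}(g)\sim C_\mu n^{1/6}\exp\{-3(\lambda_1n/4)^{1/3}\}.
\]
Examples are \(\Z[1/6]\rtimes\Z^2\) and Baumslag's group
\(\mathbb F_p[t,t^{-1},(1+t)^{-1}]\rtimes\Z^2\). For
\(\mathbb F_p[t,t^{-1}]\rtimes\Z\) we recover the form of the lamplighter
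asymptotics in \cite{Re,BW}.

For an explicit case, let \(\theta_k=2\cos(2\pi k/7)\) for \(k=1,2,3\). Let
\(\mu\) be uniform on the eight maps \(y\mapsto y\pm1\) and
\(y\mapsto\theta_k^{\pm1}y\). Since \(\theta_1\theta_2\theta_3=1\), they
generate a group \(\Z^3\rtimes\Z^2\). The three numbers \(|\ell_j|^2\) all
equal \(\sigma^2:=\frac14\sum_k\log^2|\theta_k|\). Thus \(P(s)\) is an
equilateral triangle of height \(\bar s/\sigma\). It follows that
\(\lambda_1=2\pi^2\sigma^2\) and \(\kappa=3(\pi^2\sigma^2/2)^{1/3}\).

\paragraph{Other exponents.}
In a totally real field of degree \(d\ge3\), choose two units whose
logarithms span a plane on which the \(d\) coordinate forms are pairwise
linearly independent. This is possible because the condition is Zariski open
and nonempty. The units act on the ring of integers, and the resulting group
\(\Z^d\rtimes\Z^2\) has \(m=d\). Its exponent is \((d-2)/6\), so every
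positive multiple of \(1/6\) occurs in rank two.

\paragraph{Discussion.}
No Diophantine condition on the facets is needed. Equidistribution is applied
only at a fixed horizon, and recurrence of the walks \(\ell_j(S)\) controls
the rest. The theorem does not cover all polycyclic groups: zero weights,
nontrivial Jordan blocks and nonabelian normal subgroups \(N\) are excluded.
Symmetry of \(\mu\) is used throughout the spectral argument.

\appendix
\section{Verification of the variational inputs}\label{app:variational}

This appendix proves Proposition~\ref{prop:variational} and the regularity
estimates used in Section~\ref{sec:boundary}. It does not depend on
Sections~\ref{sec:traps} and~\ref{sec:boundary}, and the polytopes are not
assumed to be simple.

Let \(\mathcal O:=\{s:P(s)\ne\emptyset\}\), an open convex cone. Domain
monotonicity, translation invariance and scaling show that \(\lambda\) is
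continuous on \(\mathcal O\). A convex body lies in a slab whose width is at
most a dimensional constant times its inradius. Therefore
\begin{equation}\label{eq:inradius}
 \lambda(s)\ge\gamma\,(\operatorname{inradius}P(s))^{-2}.
\end{equation}
As before, \(t\) and \(\rho\) are the smallest and second smallest of the
\(t_j\). The boundary of \(P(s)\) consists of the open facets \(\Gamma_j\),
some possibly empty, and of a set contained in finitely many affine subspaces
of codimension two.

\subsection{Regularity of the ground state}

\begin{lemma}[Estimates near facets and edges]\label{lem:regularity}
Uniformly for \(s\) in compact subsets of \(\mathcal O\), we have on \(P(s)\)
\[
 \Phi_s\le Ct,\qquad|\nabla^k\Phi_s|\le C_k\rho^{1-k}\quad(k\ge1).
\]
For each \(s\in\mathcal O\) there is \(\alpha\in(0,1)\) such that
\(|\nabla\Phi_s|\le C\rho^\alpha\). If \(s\to s^0\in\mathcal O\), then
\(\Phi_s\to\Phi_{s^0}\) uniformly, and near each point of an open facet of
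\(P(s^0)\) the odd extensions across the facet converge smoothly.
\end{lemma}

\begin{proof}
Comparison with the free heat kernel gives \(\Phi_s\le C\), so
\(-\Delta\Phi_s\le C\). The barriers \(Ct_j(C'-t_j)\) give
\(\Phi_s\le Ct\). If \(t(x)\ge\gamma\rho(x)\), apply interior estimates in a
ball of radius comparable to \(\rho(x)\). Otherwise, such a ball centered on
the nearest facet meets no other bounding hyperplane, and we apply interior
estimates to the odd extension of \(\Phi_s\). In both cases the function is
\(O(\rho(x))\) on the ball. This proves the derivative bounds.

If \(\ell_i\) and \(\ell_j\) are independent, \(P(s)\) lies in the wedge
\(\{t_i>0,t_j>0\}\). In polar coordinates \((\varrho,\vartheta)\) transverse
to its edge, the wedge is \(\{|\vartheta|<\vartheta_0\}\) with
\(\vartheta_0<\pi/2\). For small \(\alpha\), the function
\(\varrho^{1+\alpha}\cos((1+2\alpha)\vartheta)\) is nonnegative and has
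Laplacian at most \(-\gamma\) on \(P(s)\). Hence
\(\Phi_s\le C\max(t_i,t_j)^{1+\alpha}\). For opposite forms this bound is
trivial, because \(\max(t_i,t_j)\ge\gamma\). So
\(\Phi_s\le C\rho^{1+\alpha}\), and the same interior estimates give
\(|\nabla\Phi_s|\le C\rho^\alpha\).

The functions \(\Phi_s\) are uniformly Lipschitz. Any limit as \(s\to s^0\)
is a nonnegative normalized Dirichlet eigenfunction of \(P(s^0)\), and so
equals \(\Phi_{s^0}\). Interior estimates for the odd extensions give the
last assertion.
\end{proof}

\subsection{The second variation}

Fix \(s\) with positive coordinates, and fix \(v\in\R^m\). For small
\(\tau\ge0\), write \(P_\tau=P(s+\tau v)\) and
\(\lambda_\tau=\lambda(s+\tau v)\), and drop the index when \(\tau=0\). Put
\(\Phi=\Phi_s\) and
\(\beta_j:=\frac12|\ell_j|^2\int_{\Gamma_j}g_j^2\dd\omega_j\).

\begin{lemma}[Second-order expansion]\label{lem:expansion}
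There is \(q(v)\in\R\) such that, as \(\tau\downarrow0\),
\[
 \lambda_\tau=\lambda-\tau\sum_j\beta_jv_j+\tau^2q(v)+o(\tau^2).
\]
Ground states \(\Psi_\tau\) of \(P_\tau\) can be normalized so that
\((\Psi_\tau-\Phi)/\tau\to w\) in \(C^\infty_{\mathrm{loc}}(P)\). The limit
\(w\) extends smoothly to each \(\Gamma_j\), where it equals \(v_jg_j\).
\end{lemma}

\begin{proof}
Suppose first that \(v\ge0\). Then
\(P\subseteq P_\tau\subseteq(1+C\tau)P\). Normalize by
\(\int_P\Psi_\tau\Phi=1\). The gradients of both functions are bounded, and
smooth up to the open facets. Green's formula on \(P\) therefore gives
\begin{equation}\label{eq:green}
 \lambda-\lambda_\tau
 =\frac12\sum_j|\ell_j|^2\int_{\Gamma_j}\Psi_\tau g_j\dd\omega_j .
\end{equation}
Put \(w_\tau:=(\Psi_\tau-\Phi)/\tau\). By Lemma~\ref{lem:regularity},
\(w_\tau\) is uniformly bounded on \(\partial P\) and tends to \(v_jg_j\) on
\(\Gamma_j\). Hence \((\lambda-\lambda_\tau)/\tau\to\sum_j\beta_jv_j\). In
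\(P\),
\[
 (\tfrac12\Delta+\lambda)w_\tau=\frac{\lambda-\lambda_\tau}\tau\Psi_\tau,
 \qquad\int_Pw_\tau\Phi=0 .
\]

Let \(k_\tau\) be the harmonic extension of \(w_\tau|_{\partial P}\). It is
uniformly bounded. It converges pointwise, since harmonic measure does not
charge subspaces of codimension two. The function
\(w_\tau-k_\tau\in H_0^1(P)\) solves an equation for
\(\frac12\Delta+\lambda\) whose right side is uniformly bounded and converges
in \(L^2\). Its component along \(\Phi\) also converges. Since \(\lambda\) is
simple, \(w_\tau\) converges in \(L^2(P)\) to some \(w\), and hence also in
\(C^\infty_{\mathrm{loc}}(P)\). The supremum of an \(H_0^1\) solution is
bounded by a constant times the sum of its \(L^2\) norm and the supremum of
the right side \cite[Theorem~8.15]{GT}. Thus \(|w_\tau|\le C\) on \(P\).

Let \(n_j\) be the normal vector to \(\Gamma_j\) with \(\ell_j(n_j)=1\), and
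set
\[
 \widetilde w_\tau(x):=\tau^{-1}\{\Psi_\tau(x+\tau v_jn_j)-\Phi(x)\}.
\]
These functions are uniformly bounded on \(P\) and converge in \(L^2\) to
\(w+v_j\partial_{n_j}\Phi\). Take \(y\in\Gamma_j\) with
\(\rho(y)\ge C\tau\). In a half-ball of radius \(\gamma\rho(y)\) about \(y\),
the function \(\widetilde w_\tau\) vanishes on the flat side and satisfies
the equation of \(w_\tau\) with a translated right side. Odd reflection and
interior estimates give \(|\nabla\widetilde w_\tau|\le C/\rho(y)\) on a
smaller half-ball, and smooth convergence up to \(\Gamma_j\). In particular,
\(w=v_jg_j\) there.

Now
\(\Psi_\tau(y)=\Phi(y-\tau v_jn_j)+\tau\widetilde w_\tau(y-\tau v_jn_j)\).
Together with \(|\nabla^2\Phi|\le C/\rho\), this shows that
\[
 \tau^{-2}\{\Psi_\tau(y)-\tau v_jg_j(y)\}
\]
converges for each \(y\in\Gamma_j\) and is bounded in modulus by
\(C/\rho(y)\). The bound also holds when \(\rho(y)<C\tau\), since the
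expression is always \(O(1/\tau)\). Moreover,
\(g_j/\rho\le C\sum_{i\ne j}t_i^{\alpha-1}\), which is integrable on
\(\Gamma_j\). Dominated convergence in \eqref{eq:green} gives the expansion.

For general \(v\), choose \(b>0\) with \(v':=v+bs\ge0\). Then
\[
 s+\tau v=(1-b\tau)(s+\tau'v'),\qquad\tau':=\tau/(1-b\tau).
\]
Scaling transfers the expansion from \(v'\) to \(v\). The linear coefficient
is as stated, because the case \(v=s\) gives \(\sum_j\beta_js_j=2\lambda\).
If \(w'\) is the limit for \(v'\), the dilated ground states give
\(w=w'+b\,x\cdot\nabla\Phi\). On \(\Gamma_j\) this equals
\((v_j'-bs_j)g_j=v_jg_j\).
\end{proof}

\subsection{Nondegeneracy}

We use the following consequence of a theorem of Andrews and Clutterbuck
\cite[Theorem~1.5]{AC}: the Dirichlet ground state \(\Psi\) of a bounded
convex domain satisfies
\(\nabla^2(-\log\Psi)\ge\pi^2/\operatorname{diam}^2\). It passes from smooth
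strictly convex domains to polytopes by exhaustion. The test function in the
next proof is the one used in \cite{Co}.

\begin{lemma}[Strict second variation]\label{lem:strict}
The function \(\lambda\) is convex on \(\mathcal O\). If \(q(v)=0\) in
Lemma~\ref{lem:expansion}, there is \(a\in\R^r\) such that
\(v_j=\ell_j(a)\) for every \(j\) with \(\beta_j>0\).
\end{lemma}

\begin{proof}
The function \(u_\tau:=-\log\Psi_\tau\) has positive definite Hessian and
tends to infinity at \(\partial P_\tau\). Its Legendre transform
\(u_\tau^*\) is therefore smooth on \(\R^r\), with positive definite Hessian
\(\mathsf B_\tau\). The eigenvalue equation
\(\Delta u_\tau=|\nabla u_\tau|^2+2\lambda_\tau\) becomes
\[
 \Tr\mathsf B_\tau(z)^{-1}=|z|^2+2\lambda_\tau,\qquad z\in\R^r .
\]
Let \(u\) be the Legendre transform of \(\frac12(u_0^*+u_\tau^*)\), that is,
\[
 u(x)=\min\{\tfrac12u_0(y)+\tfrac12u_\tau(y'):y+y'=2x\}.
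\]
It is smooth on \(\frac12(P+P_\tau)\subseteq P_{\tau/2}\) and has compact
sublevel sets there. The function \(\varphi:=\e^{-u}\) satisfies
\[
 -\tfrac12\Delta\varphi
 =\Bigl\{\frac{\lambda+\lambda_\tau}2-J_\tau(\nabla u)\Bigr\}\varphi,\qquad
 J_\tau:=\frac{\Tr\mathsf B_0^{-1}+\Tr\mathsf B_\tau^{-1}}4
 -\frac12\Tr\Bigl(\frac{\mathsf B_0+\mathsf B_\tau}2\Bigr)^{-1}.
\]
The map \(\mathsf B\mapsto\Tr\mathsf B^{-1}\) is convex on positive definite
matrices, so \(J_\tau\ge0\). Multiply the equation by \((\varphi-\eps)^+\),
integrate, use the variational characterization of \(\lambda_{\tau/2}\), and
let \(\eps\downarrow0\). This gives
\begin{equation}\label{eq:deficit}
 0\le\int J_\tau(\nabla u)\varphi^2
 \le\Bigl(\frac{\lambda+\lambda_\tau}2-\lambda_{\tau/2}\Bigr)\int\varphi^2 .
\end{equation}
The argument so far applies to any two points of \(\mathcal O\). Since
\(\lambda\) is continuous, it is convex.

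If \(q(v)=0\), the right side of \eqref{eq:deficit} is \(o(\tau^2)\). By
Lemma~\ref{lem:expansion} and the implicit function theorem,
\[
 \mathsf B_\tau=\mathsf B_0+\tau\nabla^2f+o(\tau)
 \quad\text{locally uniformly},\qquad f:=(w/\Phi)\circ\nabla u_0^* .
\]
On compact convex sets of positive definite matrices, \(\Tr\mathsf B^{-1}\)
is strongly convex. Hence
\(J_\tau\ge\gamma|\mathsf B_\tau-\mathsf B_0|^2\) on any fixed ball of values
of \(z\). Under the change of variables \(z=\nabla u(x)\), both \(\varphi\)
and the Jacobian \(\det\frac12(\mathsf B_0+\mathsf B_\tau)\) are bounded
below on that ball. So \eqref{eq:deficit} forces \(\nabla^2f\equiv0\).

Thus \(f(z)=a\cdot z+b\), which means that \(w=-a\cdot\nabla\Phi+b\Phi\). On
\(\Gamma_j\) this reads \(v_jg_j=\ell_j(a)g_j\). If \(\beta_j>0\), then
\(g_j\) is not identically zero, and \(v_j=\ell_j(a)\).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:variational}]
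Convexity of \(I\) follows from Lemma~\ref{lem:strict}. If \(I(s)\le M\),
translate \(P(s)\) so that the origin is the center of a largest inscribed
ball. By \eqref{eq:inradius}, we then have \(\gamma_M\le s_j\le M\) for all
\(j\), with \(\gamma_M>0\). Continuity gives a minimizer \(s^*\) with
positive coordinates.

At \(s^*\), Lemma~\ref{lem:expansion} yields
\(\sum_j(1-\beta_j)v_j\ge0\) for every \(v\). Hence \(\beta_j=1\) for all
\(j\), which is \eqref{eq:balance}. It follows that
\(\tau^{-2}\{I(s^*+\tau v)-\kappa\}\to q(v)\ge0\). These functions of \(v\)
are convex, so the convergence is locally uniform. By
Lemma~\ref{lem:strict}, \(q(v)=0\) only if \(v\in\ell(\R^r)\). Finally, if
\(s'\) is another minimizer, then \(I\) is constant on the segment from
\(s^*\) to \(s'\). So \(q(s'-s^*)=0\), and \(s'-s^*\in\ell(\R^r)\).
\end{proof}

\end{document}
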